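\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{Surfaces without Focal Points are Limits of Anosov Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed orientable surface of genus at least two. Jane and Ruggiero conjectured that every metric without conjugate points on $M$ is a $C^{2}$ limit of metrics with Anosov geodesic flow. This was known in nonpositive curvature and for particular families of examples. We prove it for every smooth metric without focal points, with convergence in the $C^{\infty}$ topology. No assumption is made on the region of positive curvature or on the order of vanishing of the curvature.
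\end{abstract}

\noindent \textit{AMS 2020 subject classification:} Primary: 37D40, 53C22. Secondary: 37D20, 37E40.

\noindent \textit{Key words and phrases:} Anosov geodesic flows, focal points, Green bundles, flat strips, generating functions.

\section{Introduction}

In this paper we show that every $C^{\infty}$ metric without focal points, on a closed orientable surface of genus at least two, is a $C^{\infty}$ limit of Anosov metrics. A metric is called Anosov if its geodesic flow is.

A metric without conjugate points has two invariant line bundles, the stable and unstable Green bundles. Eberlein \cite{eb} proved that it is Anosov exactly when they are everywhere transversal. Anosov metrics have no conjugate points (Klingenberg \cite{kl}), and they form the $C^{2}$ interior of the set of metrics without conjugate points (Ruggiero \cite{ru}). Jane-Ruggiero \cite{jr} conjectured that, on a surface of higher genus, this set is the $C^{2}$ closure of its interior.

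The conjecture holds for nonpositively curved metrics, which the Ricci flow deforms to negatively curved ones. The next class in the usual hierarchy is that of metrics without focal points, which may have regions of positive curvature (Gulliver \cite{gu}). One family of such metrics was treated in \cite{jr} by means of the Ricci-Yang-Mills flow. Guglielmo-Ruggiero \cite{gr} survey the problem and construct conformal paths of Anosov metrics when the positive curvature lies in small, well separated discs. Further examples that agree with the conjecture appear in Donnay-Visscher \cite{dv}. Our Theorem \ref{main} settles the whole class of metrics without focal points. We do not settle the conjecture for metrics that have focal points.

Without focal points, the Green bundles coincide precisely along the flat geodesics, those on which the curvature vanishes identically. It is easy to lower the curvature by $\varepsilon$ along all of them. But this also bends the geodesics by a force of order $\varepsilon$, and the curvature may change sign infinitely often near a flat geodesic. So there is always a layer where the curvature is too large to be dominated by the perturbation, while the hyperbolicity is too weak for a stability argument. We first rebuild the metric in these layers, and only afterwards lower the curvature.

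The paper is organized as follows. Section \ref{prelim} collects known facts.

In Section \ref{flat} we prove that the flat geodesics fill finitely many flat cylinders. Whether they must be closed is a question from \cite{bm}, studied in \cite{rh}, \cite{wu} and \cite{wlw}. Those papers do not give the statement we need, so we include a full proof. It is a quantitative form of the idea, found in Galperin-Kr\"{u}ger-Troubetzkoy \cite{gkt} and Coud\`{e}ne-Schapira \cite{cs}, that two flat strips crossing at a small angle produce a wider one.

In Section \ref{return} we describe the geodesics near a cylinder by a generating function, as in Aubry-Mather theory (see Bangert \cite{ba}). Their behavior is governed by one function $U$, the length of the geodesic loops around the cylinder.

Section \ref{conditions} states three conditions on a sequence of metrics, and Section \ref{technical} contains the main technical lemma, by which they imply the Anosov property. In Section \ref{construction} we construct such a sequence. The cylinders may cross each other, so their boundaries have to be treated in a suitable order.

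\section{Surfaces without focal points}\label{prelim}

From now on $M$ is a closed orientable surface of genus at least two, and $g$ is a $C^{\infty}$ metric without focal points, with curvature $K$. The universal covering is $\widetilde{M}$ and the deck group is $\Gamma$. Geodesics have unit speed. The unit tangent bundle of any metric is identified with the bundle $SM$ of directions. By a Jacobi field we mean a solution of $Y''+KY=0$.

We use the following facts, for which we refer to \cite{eb}, \cite{es}, \cite{os} and \cite{pe}.

\begin{enumerate}
\item Geodesics of $\widetilde{M}$ are minimizing, and two of them meet at most once. Each one has global Fermi coordinates $(t,y)$, in which $g=dy^{2}+G^{2}dt^{2}$ with $G(t,0)=1$, $G_{y}(t,0)=0$ and $G_{yy}=-KG$. In them any geodesic satisfies
\begin{equation}\label{fermi}
\ddot{y}=GG_{y}\dot{t}^{2},\qquad \dot{y}^{2}+G^{2}\dot{t}^{2}=1.
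\end{equation}

\item The radial Jacobi field $R$, with $R(0)=0$ and $R'(0)=1$, is increasing and $|R(t)|\rightarrow\infty$ as $|t|\rightarrow\infty$.

\item There are continuous functions $u^{-}\leq 0\leq u^{+}$ on $SM$, the slopes of the Green bundles, such that $J^{\pm}=\exp\int u^{\pm}$ are Jacobi fields along every geodesic. One has $R'/R>u^{+}$ for $t>0$.

\item Two geodesics of $\widetilde{M}$ at finite Hausdorff distance bound a flat strip.

\item (Eberlein's criterion.) Any metric on $M$ with no conjugate points and no nonzero bounded Jacobi field is Anosov.
\end{enumerate}

By the second and third facts, a Jacobi field that is bounded in the past is a multiple of $J^{+}$. Also, $u^{-}(v)=u^{+}(v)$ if and only if the geodesic $\gamma_{v}$ is \emph{flat}, that is, $K\circ\gamma_{v}\equiv 0$. We write $Z\subset SM$ for the compact set of these directions.

The \emph{strip} of a flat geodesic of $\widetilde{M}$ is the union of the geodesics at finite Hausdorff distance from it. It is a maximal flat strip. Its width is finite, since $g$ is not flat, and may be zero.

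Finally, $\widetilde{M}$ is Gromov hyperbolic. Thinness of triangles gives a constant $D>1$ such that the distance $\Delta(t)$ between the points at time $t$ of any two geodesics satisfies
\begin{equation}\label{thin}
\Delta(t_{1})\leq 1,\ \ \Delta(t_{2})\leq B,\ \ B\geq 1\quad\Longrightarrow\quad \Delta(t)<D\ \text{ for } t_{1}\leq t\leq t_{2}-B.
\end{equation}

\section{Flat geodesics}\label{flat}

Given $0<\kappa<\max|K|$, let $E(w,T)$ be the set of $v\in SM$ such that
\[
\dist\left(\gamma_{v}(t),\{|K|\geq\kappa\}\right)\geq w\qquad\text{for }|t|\leq T.
\]
We denote by $\vol$ the Liouville probability measure.

\begin{lemma}\label{corridor}
There are $a,c,C>0$, depending only on $g$, such that
\[
\vol\,E(w,T)\leq Cw^{-a}T^{-3/4}\qquad\text{whenever }\kappa T^{2}\leq c.
\]
\end{lemma}

\begin{proof}
Let $a$ be a large integer and $N=a^{4}$. The set $E(w,T)$ is empty if $w$ exceeds the diameter $d$ of $M$. Take $w\leq d$ and $T\geq T_{0}$, and put $\theta=2Nw/T$.

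Let $v\in E(w,T)$. In the Fermi coordinates of $\gamma_{v}$ we have $|K|<\kappa$ on the rectangle $|t|\leq T$, $|y|<w$. There $G=1+O(\kappa w^{2})$, and (\ref{fermi}) gives $|\ddot{y}|\leq 3\kappa w$ and $|\dot{t}|=1+O(\dot{y}^{2}+\kappa w^{2})$. Hence, if $c$ is small and $T_{0}$ is large in terms of $a$ and $d$, the following holds.

\smallskip
$(\ast)$ A geodesic leaving $(t_{0},y_{0})$ at an angle $\alpha\in[-\theta,\theta]$ with $\partial_{t}$ is, at time $s\in[-T/2,T/2]$, within $w/(100a)$ of $(t_{0}+s,y_{0}+\alpha s)$, and its angle with $\partial_{t}$ is less than $1/100$, as long as it stays in the rectangle.
\smallskip

Write $v_{\alpha}$ for $v$ rotated by $\alpha$, and put
\[
E_{1}=E\left((1-2/a)w,\ T/(2aN)\right),\qquad E_{2}=E\left(1.1w,\ T/(20N)\right).
\]
By $(\ast)$, $v_{\alpha}\in E_{1}$ for $|\alpha|\leq\theta$.

Suppose next that $v$ and $v_{\alpha}$ both belong to $E(w,T)$, with $\theta/N\leq\alpha\leq\theta$. Take $\beta\in[0.45\alpha,0.55\alpha]$ and $s\in[0.5w/\alpha,0.9w/\alpha]$, so that $s\leq T/2$. Consider a geodesic segment of length at most $1.1w$ that starts at $\gamma_{v_{\beta}}(s)$. Assume that it is tangent to $\gamma_{v_{\beta}}$ or points to the side of $\gamma_{v}$. In the coordinates of $\gamma_{v}$ it starts with $0.2w\leq y\leq 0.5w$ and $\dot{y}\leq 1/100$, so it stays in the rectangle. If it points to the other side, it stays in the rectangle of $v_{\alpha}$. In both cases it misses $\{|K|\geq\kappa\}$. Thus $\gamma_{v_{\beta}}'(s)\in E_{2}$ for $s\in[0.6w/\alpha,0.8w/\alpha]$. So $v_{\beta}$ lies in the set $B$ of directions that spend a time at least $T/(10N)$ in $E_{2}$ during $[0,T]$. By invariance of the measure, $\vol\,B\leq 10N\,\vol\,E_{2}$.

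Now cut each fiber of $SM$ into arcs with lengths in $[\theta/2,\theta]$. An arc that meets $E(w,T)$ is contained in $E_{1}$. Either its intersection with $E(w,T)$ has diameter at most $\theta/N$, or the arc contains an interval of $B$ of length $\theta/(10N)$. Therefore
\[
\vol\,E(w,T)\leq\frac{2}{N}\,\vol\,E_{1}+100N^{2}\,\vol\,E_{2}.
\]
Let $\Phi<\infty$ be the supremum of $w^{a}T^{3/4}\vol\,E(w,T)$ over $w>0$ and $\kappa T^{2}\leq c$. The terms with $T\geq T_{0}$ are at most
\[
\left(\frac{2}{N}(1-2/a)^{-a}(2aN)^{3/4}+100N^{2}(1.1)^{-a}(20N)^{3/4}\right)\Phi.
\]
For large $a$ this is at most $\Phi/2$. Hence $\Phi\leq d^{a}T_{0}^{3/4}$.
\end{proof}

Call a geodesic \emph{infinitely flat} if $K$ vanishes to infinite order at all its points. This is the case for every geodesic of a strip of positive width.

\begin{lemma}\label{infflat}
The strips of infinitely flat geodesics form a locally finite family in $\widetilde{M}$.
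\end{lemma}

\begin{proof}
For geodesics of $\widetilde{M}$ put $d_{T}(\alpha,\beta)=\max_{|t|\leq T/2}\dist(\alpha(t),\beta(t))$. Let $\mathcal{K}$ be the closed $D$-neighborhood of a compact fundamental domain. For large $T$ take $\kappa=c/T^{2}$ and $w=T^{-1/(20(a+3))}$. By Taylor's formula, $v\in E(2w,T)$ whenever $\gamma_{v}$ is infinitely flat. Consider the directions with $|t|,|y|\leq w/10$ and angle at most $w/(10T)$ in the coordinates of $\gamma_{v}$. By $(\ast)$ they lie in $E(w,T/2)$, and their geodesics are within $w$ of $\gamma_{v}$ for $d_{T}$. They fill a volume comparable to $w^{3}/T$.

By Lemma \ref{corridor}, a $1$-separated set of infinitely flat geodesics starting in $\mathcal{K}$ has therefore at most $Cw^{-a-3}T^{1/4}\leq T^{1/3}$ elements. So all these geodesics are covered by $T^{1/3}$ balls of radius $1$ for $d_{T}$.

If the lemma fails, there are infinitely flat geodesics $\alpha_{n}\rightarrow\alpha$ outside the strip of $\alpha$. We may assume that $\dist(\alpha_{n}(t),\alpha(t))$ is unbounded for $t>0$. The first positive time at which it equals $D$ tends to infinity with $n$. Moving the origin of time there, we get two infinitely flat geodesics whose distance satisfies $\Delta(0)=D$, $\Delta\leq D$ on $[-T/4,0]$, and $\Delta\leq 1$ at some earlier time.

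For each multiple $j$ of $D+4$ in $[0,T/4]$, restart the pair at time $-j$ and move it into $\mathcal{K}$ by one element of $\Gamma$. There are more than $T^{2/3}$ values of $j$, so two of them, $j<j'$, give the same pair of balls. Then $|\Delta(t-j)-\Delta(t-j')|\leq 4$ for $|t|\leq T/2$. In particular $\Delta(j'-j)\leq D+4$. As $j'-j\geq D+4$, (\ref{thin}) gives $\Delta(0)<D$, a contradiction.
\end{proof}

A locally finite $\Gamma$-invariant family of strips has finitely many orbits, and the stabilizer of each strip acts cocompactly on it. The stabilizer acts freely and preserves orientation, so it is generated by a translation $A(t,y)=(t+L,y)$ in Fermi coordinates.

\begin{proposition}\label{finite}
The family of all strips is locally finite. Hence there are finitely many strips modulo $\Gamma$, each one invariant under a translation.
\end{proposition}

\begin{proof}
Otherwise there are flat geodesics $\gamma_{n}\rightarrow\gamma$ outside the strip $S$ of $\gamma$. Use the Fermi coordinates of $\gamma$. For each $t$, with at most one exception, the $\gamma_{n}$ provide zeros of $K(t,\cdot)$ that are different from $0$ and accumulate at $0$. So $\gamma$ is infinitely flat, and $S$ is invariant under a translation $A$.

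We may assume that the distance from $\gamma_{n}(s)$ to $S$ is unbounded for $s>0$. Restart $\gamma_{n}$ at the first positive time when this distance is $1$, translate by a power of $A$, and take a limit. We get a flat geodesic $\beta\not\subset S$ with $\dist(\beta(s),S)\leq 1$ for $s\leq 0$. By maximality of $S$, $A\beta\neq\beta$.

The lines $t=\mathrm{const}$ are geodesics that leave $S$. So the past half of $\beta$ is the graph, over a half-line, of a bounded function $f(t)$ with bounded slope. The difference $f(t)-f(t-L)$ vanishes at most once and its integrals telescope, so it is integrable. Hence the distance $y(s)$ from $A\beta(s)$ to $\beta$ is positive and integrable near $-\infty$, and tends to $0$.

In the Fermi coordinates of $\beta$, the curvature vanishes at both ends of the normal segment that reaches $A\beta(s)$. So $|K|\leq Cy(s)^{2}$ on this segment, and (\ref{fermi}) gives $|\ddot{y}|\leq Cy^{3}$. Choose a very negative $s$ such that $h=y(s)$ is the maximum of $y$ on $(-\infty,s]$, and put $X=\int_{-\infty}^{s}y$. Then $|\dot{y}|\leq Ch^{2}X$ on $(-\infty,s]$. Thus $y\geq h/2$ on an interval of length $1/(2ChX)$, and so $X\geq 1/(4CX)$. This is impossible, since $X\rightarrow 0$ as $s\rightarrow-\infty$.
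\end{proof}

\section{Geodesics near a strip}\label{return}

Fix a strip $S=\{y^{-}\leq y\leq y^{+}\}$, with stabilizer generated by $A(t,y)=(t+L,y)$. For small $\sigma>0$ put
\[
J=[y^{-}-\sigma,y^{+}+\sigma],\qquad \ell=|J|,\qquad \mathcal{B}=\{(y,z)\in J^{2}:|z-y|\leq\sigma\}.
\]

\subsection{The generating function}

Let $g'$ be a metric on $M$ that is $C^{\infty}$ close to $g$. For $(y,z)\in\mathcal{B}$ there is a unique $g'$-geodesic from $(0,y)$ to $(L,z)$ close to the $g$-geodesic. It depends smoothly on $y$, $z$ and $g'$. Let $H(y,z)$ be $L$ times its length, and let $\nu(y,z)$ be the length of the component of $\partial_{y}$ normal to it at $(0,y)$. We put
\[
U(y)=H(y,y).
\]
In the Euclidean plane, with $p=z-y$, the functions $H$ and $\nu$ would be $F(p)=L\sqrt{L^{2}+p^{2}}$ and $\nu^{0}(p)=L/\sqrt{L^{2}+p^{2}}$. Write $Q=H-F$.

\begin{lemma}\label{sign}
For the metric $g$, the function $U$ is constant on $[y^{-},y^{+}]$, with $U'>0$ to the right and $U'<0$ to the left of this interval.
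\end{lemma}

\begin{proof}
The geodesics of $S$ are minimizing, so $A$ moves every point by at least $L$. Hence $U\geq L^{2}$, with equality on $[y^{-},y^{+}]$. By the first variation formula a critical point of $U$ gives an $A$-invariant geodesic, and such a geodesic lies in $S$.
\end{proof}

For the metric $g$, the $2$-jet of $Q$ vanishes at $(y,y)$ when $y^{-}\leq y\leq y^{+}$. So we may assume that $|U'|,|U''|\leq 1/10$ and that $-H_{12}$ and $\nu$ are close to $1$.

Let $e>0$ be an upper bound for $\|Q\|_{C^{4}(\mathcal{B})}$ and $\|\nu-\nu^{0}\|_{C^{1}(\mathcal{B})}$. Both $e$ and $\ell$ are kept bounded in terms of $g$. Below, $C$ and the constants in $O(\cdot)$ depend only on $g$, and $c_{0}>0$ is small in terms of them. We fix positive constants such that
\begin{equation}\label{constants}
\lambda\leq 1,\qquad (\lambda+e)\ell\leq c_{0},\qquad e\leq c_{0}\lambda\Lambda,\qquad \sigma\leq c_{0}\min(e,\lambda).
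\end{equation}
This is done as follows.

\begin{enumerate}
\item If $S$ has width zero we fix $e$, take $\lambda=1$ and $\Lambda=e/c_{0}$, and then take $\sigma$ small.

\item If $S$ has positive width then, for $g$, the functions $Q$ and $\nu-\nu^{0}$ vanish on $[y^{-},y^{+}]^{2}$. So $e$ can be made arbitrarily small by taking $\sigma$ small and $g'$ close to $g$. We choose $\Lambda\in(0,1]$ first, and then $\lambda$, $e$ and $\sigma$.
\end{enumerate}

\subsection{Runs}

A \emph{run} is a sequence $(y_{i})$, with $(y_{i},y_{i+1})\in\mathcal{B}$, such that the segments joining the vertices $(iL,y_{i})$ form a $g'$-geodesic. This means that
\[
\mathcal{E}(y_{i-1},y_{i},y_{i+1}):=H_{2}(y_{i-1},y_{i})+H_{1}(y_{i},y_{i+1})=0.
\]
Put $p_{i}=y_{i+1}-y_{i}$, $P_{i}=\max(|p_{i-1}|,|p_{i}|)$ and $k_{i}=U'(y_{i})$. Expanding at $(y_{i},y_{i})$, the contribution of $Q$ to $\mathcal{E}$ is $k_{i}+Q_{12}(y_{i},y_{i})(p_{i}-p_{i-1})+O(eP_{i}^{2})$. That of $F$ is $F'(p_{i-1})-F'(p_{i})$. Hence
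\begin{equation}\label{newton}
p_{i}-p_{i-1}=\theta_{i}k_{i}+O(eP_{i}^{2}),\qquad 1/2\leq\theta_{i}\leq 2.
\end{equation}

Let $t_{i}$ be the time of the $i$-th vertex and $\nu_{i}=\nu(y_{i},y_{i+1})$. The formula $Y(t_{i})=\nu_{i}\xi_{i}$ identifies the Jacobi fields with the solutions of the linearized equation
\[
(\mathcal{L}\xi)_{i}:=b_{i}(\xi_{i+1}-\xi_{i})-b_{i-1}(\xi_{i}-\xi_{i-1})-q_{i}\xi_{i}=0.
\]
Here $b_{i}=-H_{12}(y_{i},y_{i+1})\in[1/2,2]$, and $q_{i}$ is the sum of the three partial derivatives of $\mathcal{E}$. The same expansion, with $Q_{1}+Q_{2}$ in place of $Q$, and the definition of $e$ give
\begin{equation}\label{potential}
q_{i}=U''(y_{i})+O\left(e(|k_{i}|+P_{i}^{2})\right),\qquad \log\frac{\nu_{i+1}}{\nu_{i}}=O\left(e(P_{i}+P_{i+1})\right).
\end{equation}
Since $g'$ is close to $g$, on $[t_{i},t_{i+1}]$ a Jacobi field is a combination of its two end values with bounded nonnegative coefficients. So $Y$ is positive if $\xi$ is.

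\begin{definition}
The metric $g'$ is adapted to $S$ if there are a closed interval $I\subset J$ and an interior point $y_{\ast}$ of $I$ such that $U'$ has the sign of $y-y_{\ast}$ on $J$, and $U''>\Lambda|U'|$ on $I$.
\end{definition}

For the rest of this section $g'$ is adapted. A piece $y_{0},y_{1},\ldots$ of a run is \emph{outgoing} if $p_{0}\geq 0$ and $y_{1}\geq y_{\ast}$. Our estimates are unchanged by the reflections $i\mapsto-i$ and $y\mapsto-y$, and we use the same word for the reflected situations.

\begin{lemma}\label{outgoing}
Along an outgoing piece, $0\leq p_{j}\leq 2p_{i}$ for $0\leq j\leq i$. For $i\geq 1$ one has also
\[
k_{i}\leq Cp_{i},\qquad p_{i+1}\leq Cp_{i},\qquad \sum_{j=1}^{i}\left(|p_{j}-p_{j-1}|+p_{j}^{2}\right)\leq Cp_{i}.
\]
\end{lemma}

\begin{proof}
Suppose that $p_{i-1}\geq 0$ and $k_{i}\geq 0$. If $p_{i}<0$, then (\ref{newton}) gives $P_{i}\leq CeP_{i}^{2}$, against (\ref{constants}). So $p_{i}\geq 0$, and then $p_{i}\geq p_{i-1}(1-Cep_{i-1})$. Since $\sum p_{j}\leq\ell$ and $e\ell\leq c_{0}$, the first assertion follows by induction.

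Now (\ref{newton}) gives $k_{i}\leq Cp_{i}$. Hence $k_{i+1}\leq k_{i}+p_{i}\leq Cp_{i}$ and $p_{i+1}\leq Cp_{i}$. Finally, $\sum_{j\leq i}p_{j}^{2}\leq 2\ell p_{i}$, and the negative part of $p_{j}-p_{j-1}$ is at most $Cep_{j-1}^{2}$.
\end{proof}

An index $i\geq 1$ of an outgoing piece is \emph{fast} if $\max(k_{i-1},k_{i})<\lambda p_{i-1}^{2}$, and \emph{slow} otherwise. If $i$ is slow and $y_{i}\in I$, then $k_{i-1}\leq k_{i}$, so that $\lambda p_{i-1}^{2}\leq k_{i}$. By (\ref{constants}), (\ref{newton}) and (\ref{potential}) we get in this case
\begin{equation}\label{slow}
P_{i}^{2}+|p_{i}-p_{i-1}|\leq Ck_{i}/\lambda,\qquad ek_{i}/\lambda\leq c_{0}U''(y_{i}),\qquad q_{i}\geq U''(y_{i})/2.
\end{equation}

After a fast index no convexity of $U$ is needed. The reason is that the difference between a geodesic and its translate by $A$ is almost a Jacobi field.

\begin{lemma}\label{fast}
Let $m\leq N$ be a fast index of an outgoing piece, in a run that contains $y_{-1},\ldots,y_{N+2}$. If $\mathcal{L}\xi=0$ and $\xi_{m}\geq\xi_{m-1}>0$, then $0<\xi_{j}\leq C\xi_{i}$ for $m-1\leq j\leq i\leq N$.
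\end{lemma}

\begin{proof}
We have $0\leq k_{m}<\lambda p_{m-1}^{2}$ and $|k_{m}-k_{m-1}|\leq p_{m-1}/10$. So $p_{m-2}$ and $p_{m}$ are comparable to $p_{m-1}>0$. Put $d_{i}=y_{i+1}-y_{i-1}$, which is comparable to $p_{i}$ for $i\geq m-1$. Put also $D_{i}=\sum_{|j-i|\leq 1}|p_{j}-p_{j-1}|$. We claim that
\begin{equation}\label{approx}
|(\mathcal{L}d)_{i}|\leq Cep_{i}(D_{i}+p_{i}^{2}),\qquad i\geq m.
\end{equation}
Indeed, let $X_{i}=(y_{i-1},y_{i},y_{i+1})$ and expand $0=\mathcal{E}(X_{i+1})-\mathcal{E}(X_{i-1})$ at $X_{i}$. The linear term is $-(\mathcal{L}d)_{i}$. The vectors $X_{i+1}-X_{i}$ and $X_{i}-X_{i-1}$ have size $O(p_{i})$ and differ by $O(D_{i})$. So the quadratic terms coming from $Q$ contribute $O(ep_{i}D_{i})$, and their remainders contribute $O(ep_{i}^{3})$. The remainder coming from $F$ is $O(p_{i}D_{i}^{2})$, because $F'''(p)=O(p)$. As $D_{i}\leq C\sigma\leq Ce$, the claim follows.

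Now let $f_{i}=\xi_{i}/d_{i}$ and $\omega_{i}=b_{i}(\xi_{i+1}d_{i}-\xi_{i}d_{i+1})$. Then
\[
f_{i+1}-f_{i}=\frac{\omega_{i}}{b_{i}d_{i}d_{i+1}},\qquad \omega_{i}-\omega_{i-1}=-\xi_{i}(\mathcal{L}d)_{i}.
\]
Since $m$ is fast, $d_{m}-d_{m-1}\leq C(\lambda+e)p_{m-1}^{2}$. Hence $\omega_{m-1}\geq-C(\lambda+e)f_{m-1}p_{m-1}^{3}$.

Suppose that $f_{m-1},\ldots,f_{i}$ are positive, with maximum $\bar{f}_{i}$. By (\ref{approx}) and Lemma \ref{outgoing}, $\omega_{i}\geq-C(\lambda+e)\bar{f}_{i}p_{i}^{3}$, so that
\[
f_{i+1}-f_{i}\geq-C(\lambda+e)\bar{f}_{i}p_{i}.
\]
Summing from the index where the maximum is attained, we get $f_{i+1}\geq(1-C(\lambda+e)\ell)\bar{f}_{i}\geq\bar{f}_{i}/2$. By induction $0<f_{j}\leq 2f_{i}$ for $j\leq i$. As $d_{j}\leq Cd_{i}$, the lemma follows.
\end{proof}

\section{Conditions on the approximating metrics}\label{conditions}

By Proposition \ref{finite}, $Z$ is a finite disjoint union of compact sets, one for each oriented strip modulo $\Gamma$. So we can fix an open neighborhood $\mathcal{N}$ of $Z$ with the following property. For $g'$ near $g$, a geodesic arc with directions in $\mathrm{cl}\,\mathcal{N}$, extended at both ends by one unit of time and five more vertices, lifts to a run near one of the strips.

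An \emph{excursion} is a geodesic arc of length at least $1$ whose two end directions are outside $\mathcal{N}$, and whose direction is in $\mathcal{N}$ at all times at distance at least $1$ from both ends.

Put $u^{0}=(u^{+}+u^{-})/2$, where $u^{\pm}$ always refer to $g$. An arc $\gamma:[T',T]\rightarrow M$ of a $g'$-geodesic is \emph{$\mu$-good} if it carries a positive Jacobi field with
\[
\frac{Y'}{Y}(T')<u^{0}(\gamma'(T'))-\mu,\qquad \frac{Y'}{Y}(T)>u^{0}(\gamma'(T))+\mu.
\]
This is an open condition on the arc and the metric.

Along a $g$-geodesic arc, normalize $J^{\pm}$ to be $1$ at the midpoint and take $Y=J^{+}+J^{-}$. Then
\[
\frac{Y'}{Y}-u^{0}=\frac{u^{+}-u^{-}}{2}\cdot\frac{J^{+}-J^{-}}{J^{+}+J^{-}}.
\]
Since $u^{+}-u^{-}$ is continuous and positive outside $Z$, we can fix $\mu>0$ such that $u^{+}-u^{0}\geq 2\mu$ outside $\mathcal{N}$, and every $g$-geodesic arc of length at least $1$ with end directions outside $\mathcal{N}$ is $\mu$-good.

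\begin{proposition}\label{criterion}
Let $g'$ be close to $g$ and adapted to every strip. If all its excursions are $\mu$-good, then $g'$ is Anosov.
\end{proposition}

\begin{proof}
If $Y$ is a positive Jacobi field on an arc and $u=Y'/Y$, then
\[
\int(f'^{2}-K_{g'}f^{2})=\int(f'-uf)^{2}+\left[uf^{2}\right].
\]
By Poincar\'{e} recurrence, almost every $v\notin\mathrm{cl}\,\mathcal{N}$ is outside $\mathcal{N}$ at arbitrarily large positive and negative times. A maximal $1$-separated set of such times, containing $0$, cuts $\gamma_{v}$ into excursions. Adding the identities above, the terms with $u^{0}$ cancel and
\[
\int(f'^{2}-K_{g'}f^{2})\geq 2\mu f(0)^{2}
\]
for all compactly supported $f$. By continuity this holds for every $v\notin\mathrm{cl}\,\mathcal{N}$. So $\gamma_{v}$ has no conjugate points.

Suppose it has a nonzero bounded Jacobi field $Y$. Moving the origin slightly, we may assume $Y(0)\neq 0$. Take $f(t)=Y(t)\chi(t/T)$, where $\chi$ is a bump function with $\chi(0)=1$. The left side equals $T^{-2}\int Y(t)^{2}\chi'(t/T)^{2}dt$, which tends to $0$ as $T\rightarrow\infty$. This is a contradiction.

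The remaining geodesics stay in $\mathrm{cl}\,\mathcal{N}$, so they are bi-infinite runs. If some $y_{i}>y_{\ast}$, then (\ref{newton}) shows that one of its neighbors is strictly larger. By Lemma \ref{outgoing} the run would then leave $J$. The case $y_{i}<y_{\ast}$ is symmetric, so $y_{i}\equiv y_{\ast}$. Here $q_{i}=U''(y_{\ast})>0$, and $\mathcal{L}$ has solutions $x^{\pm i}$ with $x>1$. Again there are no conjugate points and no nonzero bounded Jacobi fields. Eberlein's criterion applies.
\end{proof}

Now let $g_{n}\rightarrow g$ in $C^{\infty}$, and write $U_{n}$ for the function $U$ of $g_{n}$ at a given strip. Our first condition is

\begin{itemize}
\item[(C1)] Each $g_{n}$ is adapted to every strip.
\end{itemize}

The other two concern each endpoint of $I$ that is not an endpoint of $J$. We state them for the right endpoint $r=r_{n}$. They require numbers $\rho=\rho_{n}\rightarrow 0$ and $\delta=\rho^{o(1)}$, which may depend on the endpoint, with $y_{\ast}<r-2\delta$. Here $o(1)$ refers to $n\rightarrow\infty$.

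\begin{itemize}
\item[(C2)] $U_{n}''\geq\rho^{1+o(1)}$ on $[r-2\delta,r]$, and $U_{n}'(y)\leq\rho^{1-o(1)}+C(y-r)^{3}$ for $y\geq r$.

\item[(C3)] Let $\gamma$ be an arc of a run with all $y_{i}\geq r-2\delta$. If $\gamma$ is an excursion, it is $\mu$-good. In any case there is a $g$-geodesic arc of the same length whose directions, and whose fundamental matrix for the Jacobi equation, differ from those of $\gamma$ by at most $\rho$.
\end{itemize}

We call $[r-2\delta,r]$ the \emph{window}. Every geodesic that comes from the side of $y_{\ast}$ has to cross it, and either crosses fast or gains a definite amount of divergence.

\section{Main technical lemma}\label{technical}

\begin{lemma}\label{mainlemma}
If $g_{n}\rightarrow g$ satisfies (C1), (C2) and (C3), then for large $n$ all the excursions of $g_{n}$ are $\mu$-good.
\end{lemma}

We argue by contradiction. Passing to a subsequence, let $\gamma_{n}$ be an excursion of $g_{n}$ that is not $\mu$-good. The lengths tend to infinity, since a limit arc of finite length would be $\mu$-good. We may assume that the $\gamma_{n}$, extended by five vertices at each end, are runs near the same strip.

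\subsection{Splitting the run}

We split the run into two outgoing halves, and choose a solution $\xi$ with $\xi_{1}\geq\xi_{0}>0$ on each half.

If $y_{\ast}$ lies between two consecutive terms, these terms, read in the two possible orders, start the two halves. We take $\xi=1$ at both.

Otherwise we may assume that all terms exceed $y_{\ast}$, and we start both halves at a smallest term $y_{0}$. By (C3), $y_{0}\in I$, and $y_{0}<r-2\delta$ if there is a window on this side.

In both cases both halves have lengths tending to infinity. Indeed, one of them does, so $p_{0},p_{1}\rightarrow 0$ on it by Lemma \ref{outgoing}. By (\ref{newton}) and Lemma \ref{sign}, the direction at the splitting point approaches $Z$. So the time needed to leave $\mathcal{N}$ from there tends to infinity.

In the second case it follows that $p_{-1}\leq 0\leq p_{0}$. Then $P_{0}\leq Ck_{0}$ by (\ref{newton}), and $q_{0}\geq 0$ by (\ref{constants}) and (\ref{potential}). So the solution with $\xi_{0}=\xi_{1}=1$ has $\xi_{-1}\geq 1$, as required.

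Let $Y$ be the corresponding Jacobi field. By symmetry it is enough to treat the half that goes forward in time and to the right. Let $T$ be the final time of $\gamma_{n}$ and $N$ the first index with $t_{N}\geq T$. We shall prove that $Y$ is positive on this half and that, for large $n$,
\begin{equation}\label{goal}
\frac{Y'}{Y}(T)>u^{0}(\gamma_{n}'(T))+\mu.
\end{equation}

Let $j\in[1,N]$ be the first index that is fast or has $y_{j}\notin I$. By (\ref{slow}), $\xi$ is nondecreasing up to $j$, or up to $N$ if there is no such index.

\subsection{Fast crossings}

Suppose that $j$ is fast or does not exist. By Lemma \ref{fast}, $0<\xi_{i}\leq C\xi_{N}$ for $0\leq i\leq N$. Normalize $Y(t_{N})=1$ and put the origin of time at $T$. Any limit of $Y$ is a nonzero Jacobi field of $g$ that is bounded in the past. Hence it is a multiple of $J^{+}$. Since $u^{+}\geq u^{0}+2\mu$ outside $\mathcal{N}$, we get (\ref{goal}).

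\subsection{Slow crossings}

Suppose now that $j$ is slow and $y_{j}>r$. By (C2),
\[
\lambda p_{j-1}^{2}\leq\rho^{1-o(1)}+Cp_{j-1}^{3}.
\]
By (\ref{constants}) and Lemma \ref{outgoing}, $p_{i}\leq\rho^{1/2-o(1)}$ for all $i<j$. So the half has at least $\rho^{-1/2+o(1)}$ terms in the window.

On $[y_{\ast},r]$ we have $0\leq U_{n}'\leq\rho^{1-o(1)}$. This interval has length at least $\rho^{o(1)}$, and each derivative of $U_{n}$ is bounded uniformly in $n$. By interpolation, $U_{n}''\leq\rho^{1-o(1)}$ on it. We deduce that
\[
p_{0}\leq\rho^{1-o(1)}.
\]
In the first kind of splitting this follows from $\lambda p_{0}^{2}\leq k_{1}\leq\rho^{1-o(1)}p_{0}$, and in the second from $P_{0}\leq Ck_{0}$.

Put $v_{i}=b_{i}(\xi_{i+1}-\xi_{i})/\xi_{i}\geq 0$ and $z_{i}=v_{i}-C_{1}ep_{i}$, where $C_{1}$ is four times the constant in the second estimate of (\ref{potential}). The equation $\mathcal{L}\xi=0$ reads
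\[
v_{i}=q_{i}+\frac{v_{i-1}}{1+v_{i-1}/b_{i-1}}.
\]
The last fraction is at least $v_{i-1}-2v_{i-1}^{2}$. So (\ref{slow}) gives, for $1\leq i<j$,
\[
z_{i}\geq z_{i-1}-4\max(z_{i-1},0)^{2}+U_{n}''(y_{i})/4.
\]
The fraction is increasing in $v_{i-1}$, so the same estimate shows that $z_{i-1}\geq 0$ implies $z_{i}\geq 0$. Therefore $z_{i}\geq-C_{1}ep_{0}\geq-\rho^{1-o(1)}$ for all $i<j$.

In the window, $z_{i}$ increases by at least $\rho^{1+o(1)}$ at each step, as long as it is below $\rho^{0.7}$. Let $\tau=\lfloor\rho^{-0.4}\rfloor$. Then one of the first $\tau$ indices in the window, say $i$, has $z_{i}\geq\rho^{0.7}$. By (\ref{slow}), $P_{i},P_{i+1}\leq p_{i}+\rho^{1-o(1)}$. So (\ref{potential}) and the choice of $C_{1}$ give
\begin{equation}\label{gain}
\frac{Y(t_{i+1})}{Y(t_{i})}=\left(1+\frac{v_{i}}{b_{i}}\right)\frac{\nu_{i+1}}{\nu_{i}}\geq 1+\rho^{0.7}/4.
\end{equation}
Normalize $Y(t_{i+1})=1$. The next $\tau$ indices are still in the window, where $q\geq 0$. So the solution of $\mathcal{L}$ with values $0$ and $1$ at $i$ and $i+1$ is at least $\tau/4$ at $i+\tau$.

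Now apply (C3) to the arc from $t_{i}$ to $T$. Along the resulting $g$-geodesic, let $R$ be the radial field that starts at $t_{i}$, and normalize $J^{-}(t_{i})=1$. Since $R$ is increasing, $R(T)\geq R(t_{i+\tau})\geq\tau/C$. The Jacobi field of $g$ with the same initial data as $Y$ is
\[
\widehat{Y}=Y(t_{i})J^{-}+xR
\]
for some $x$, and it differs from $Y$ by $O(\rho)$ in the $C^{1}$ norm. Since $J^{-}$ is nonincreasing, (\ref{gain}) gives $x\geq\rho^{0.7}/C$. So $\widehat{Y}\geq\rho^{0.7}/C$ after $t_{i+1}$, and $Y$ is positive.

The Wronskian identity $J^{-}R\,(R'/R-u^{-})=1$ gives $J^{-}(T)\leq 1/(\mu R(T))$. Therefore
\[
\frac{Y(t_{i})J^{-}(T)}{xR(T)}\leq\frac{C}{\mu\rho^{0.7}\tau^{2}}\longrightarrow 0.
\]
Thus $\widehat{Y}'/\widehat{Y}$ at $T$ is a convex combination of $u^{-}$ and $R'/R>u^{+}$, in which the weight of $u^{-}$ tends to $0$. This proves (\ref{goal}). So $\gamma_{n}$ is $\mu$-good for large $n$, and this contradiction proves Lemma \ref{mainlemma}.

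\section{Construction of the metrics}\label{construction}

We can now prove the result announced in the introduction.

\begin{theorem}\label{main}
Let $M$ be a closed orientable surface of genus at least two. Every $C^{\infty}$ metric without focal points on $M$ is the limit, in the $C^{\infty}$ topology, of a sequence of Anosov metrics.
\end{theorem}

If $Z=\emptyset$, then $g$ is already Anosov. Otherwise, by Proposition \ref{criterion} and Lemma \ref{mainlemma}, it is enough to construct $g_{n}\rightarrow g$ satisfying the three conditions. Each $g_{n}$ is obtained by finitely many local perturbations, followed by a conformal one. Each of them is chosen after the previous ones and can be arbitrarily small.

\subsection{Ordering the edges}

An \emph{edge} is a boundary geodesic of a strip. A strip of width zero has one edge. To \emph{trim} along an edge by $\eta$ is to delete from its strip the points at distance less than $\eta$ from the edge, and to do the same in all translates by $\Gamma$.

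\begin{lemma}\label{order}
One can choose successively representatives $E_{1},\ldots,E_{s}$ of the $\Gamma$-orbits of edges, points $x_{j}\in E_{j}$, and arbitrarily small $\eta_{j}>0$, with the following property. After trimming along $E_{i}$ by $\eta_{i}$ for all $i<j$, the closed disc $D_{j}$ with center $x_{j}$ and radius $10\eta_{j}$ meets no trimmed strip other than that of $E_{j}$.
\end{lemma}

\begin{proof}
Take an edge whose orbit has not been used. By maximality of its strip, it contains a point $x$ in the closure of $\{K\neq 0\}$. This point is interior to no strip. So every trimmed strip that contains $x$ has it on an unused edge.

In normal coordinates at $x$ these strips are finitely many half-discs and diameters, with distinct boundary lines. They do not cover a neighborhood of $x$, because $K$ vanishes on them. A ray in the boundary of their union lies on an unused edge and in no other trimmed strip. Let $E_{j}$ be this edge, and take $x_{j}\neq x$ on the ray.
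\end{proof}

We take $100\eta_{j}$ smaller than the injectivity radius, the periods and the positive widths. We also take the discs with disjoint projections to $M$. For each strip we choose the origin of $t$ so that its own discs miss the lines $t\in L\mathbb{Z}$.

Since $\{K\neq 0\}$ is open and nonempty, there is $\varphi\in C^{\infty}(M)$ whose Laplacian equals $1$ on $\{K=0\}$. On a strip of positive width, the derivative of $U$ along $e^{2\varepsilon\varphi}g$ at $\varepsilon=0$ is
\[
\Psi(y)=L\int_{0}^{L}\varphi(t,y)\,dt,\qquad\text{so that}\qquad \Psi''=L^{2}.
\]
For such a strip we choose $\Lambda\in(0,1]$ with $\Lambda|\Psi'|\leq L^{2}/2$ on $[y^{-},y^{+}]$.

Then we fix the other constants in (\ref{constants}). We take $\sigma$ smaller than all $\eta_{j}$, and so small that the segments with endpoints within $\sigma$ of $E_{j}$ miss all translates of $D_{1},\ldots,D_{j}$, except the translates of $D_{j}$ along $E_{j}$. This is possible by Lemma \ref{order}.

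\subsection{Perturbation at an edge}

Suppose that the first $j-1$ perturbations have been made. Shift the coordinates so that $E_{j}=\{y=0\}$ and its strip lies in $y\leq 0$. In this subsection $U$ refers to $g$, and we subtract the constant $U(0)$ from all such functions.

The $g$-geodesics $c_{y}$ from $(0,y)$ to $(L,y)$ foliate a translate of $D_{j}$, if $\eta_{j}$ is small. On it we use as coordinates the label $y$ and the arc length $\tau$ along $c_{y}$. Fix a bump function $\beta(\tau)\geq 0$ of integral $1$, supported within $\eta_{j}$ of the center. For $\psi(y)$ supported in $[-3\eta_{j},3\eta_{j}]$, we add to the metric, $\Gamma$-equivariantly, the tensor
\[
\left((1+\psi(y)\beta(\tau)/L)^{2}-1\right)d\tau^{2}.
\]
By the first variation formula and smooth dependence on the metric, on $J\cap\{y\geq-3\eta_{j}\}$ the new function $U$ is
\begin{equation}\label{variation}
U+\psi+O(\|\psi\|_{C^{k}}^{2})\qquad\text{in the }C^{2}\text{ norm},
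\end{equation}
for some fixed $k$. There are two cases.

\medskip
\noindent\textbf{Finite order.} Suppose that $U$ vanishes to finite order at $0$. Then the strip has width zero. By Lemma \ref{sign}, the first nonzero Taylor term is a positive multiple of an even power. So $U''\geq\Lambda|U'|$ on $J$, if $\sigma$ was taken small. We take $\psi=\rho y^{2}$ times a fixed cutoff that equals $1$ on $J$. By (\ref{variation}), for small $\rho$ the new metric is adapted, with $I=J$.

\medskip
\noindent\textbf{Infinite order.} For small $\rho>0$, let $r$ be the least positive solution of $U'(r)=\rho r^{3}$, and put $m=\rho r^{3}$. It exists by Lemma \ref{sign}, and $r\rightarrow 0$ as $\rho\rightarrow 0$. Since $U'$ vanishes to infinite order, $r=\rho^{o(1)}$. By minimality of $r$,
\[
0\leq U'\leq m\ \text{ on }[0,r],\qquad U(r)\leq mr/4,\qquad U''(r)\geq 3m/r.
\]
Extend $U'|_{[0,r]}$ by zero to the left, and apply the Landau-Kolmogorov inequalities on $(-\infty,r]$. They show that each derivative of $U$ is bounded by $\rho^{1-o(1)}$ on $[0,r]$. So there is $\delta=\rho^{o(1)}$, with $\delta\leq r/100$, such that
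\begin{equation}\label{window}
U''\geq m/r\quad\text{and}\quad U'\geq 3m/4\qquad\text{on }[r-10\delta,r].
\end{equation}

We now replace $U$ by a convex function to the left of this interval. Fix a smooth nondecreasing $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For small $\rho$, the function $V=\exp(-\Lambda y)U'$ is increasing on $[r-10\delta,r]$. Hence
\[
V_{0}(y)=V(r)-\int_{y}^{r}\chi\left(\frac{x-r+10\delta}{\delta}\right)V'(x)\,dx
\]
is nondecreasing, is at least $2m/3$, and equals $V$ on $[r-9\delta,r]$. For $z\in[0,r-7\delta]$ put
\[
W(y)=\int_{0}^{y}\exp(\Lambda x)\,V_{0}(x)\,\chi\left(\frac{x-z}{\delta}\right)dx.
\]
Then $W''\geq\Lambda W'\geq 0$. If $z=0$ we have $W(r)>mr/4\geq U(r)$, and if $z=r-7\delta$ we have $W(r)\leq U(r)$. Choose $z$ with $W(r)=U(r)$. Then $W-U$, taken on $[0,r]$, extends by zero to a smooth function $\psi_{0}$ supported in $[0,r-6\delta]$.

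If the strip has positive width, fix a smooth $\zeta$ that vanishes for $y\leq-3\eta_{j}$ and satisfies $\zeta''\geq 2\zeta'>0$ for $y>-3\eta_{j}$. We take
\[
\psi=\psi_{0}+\rho^{3/2}\zeta(y)\left(1-\chi\left(\frac{y-r+5\delta}{\delta}\right)\right).
\]
If the strip has width zero, we construct $\psi_{0}$ on both sides with the same $\rho$. We then use $\zeta=y^{2}$, cut off in the same way on both sides.

Every $C^{k}$ norm of $\psi$ is at most $\rho^{1-o(1)}$. So the perturbation tends to $0$ in $C^{\infty}$, and the error in (\ref{variation}) is at most $\rho^{2-o(1)}$. On the other hand,
\[
(U+\psi)''-\Lambda|(U+\psi)'|
\]
is bounded below by a fixed positive multiple of $\rho^{3/2}$ on $[-2\eta_{j},r]$. This comes from $\zeta$ for $y\leq r-5\delta$, and from (\ref{window}) for $y\geq r-6\delta$. In width zero the same holds between the two points $r$. Hence on this interval the new function satisfies the strict inequality in the definition of an adapted metric. We take $r$ as the endpoint of $I$.

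A $g$-geodesic segment from $(0,y)$ to $(L,z)$, with $y,z\geq r-2\delta$, does not cross $c_{r-2\delta}$. So it misses the supports of all the perturbations made so far. Thus, for the present metric, $U$ is unchanged on $y\geq r-2\delta$, and the runs in this range are $g$-geodesics. Condition (C2) follows from (\ref{window}) and Taylor's formula at $r$.

In this range $U'$ has a positive lower bound. By Lemma \ref{outgoing}, the lengths of these runs are bounded, uniformly for all metrics near the present one. By compactness and the choice of $\mu$, (C3) holds for all sufficiently near metrics.

We take the later perturbations so small that they preserve (C2), (C3), the sign of $U'$ for $y\geq r-2\delta$, and all the strict inequalities obtained in this subsection.

\subsection{The interior of the strips}

After the last edge, it remains to obtain $U''>\Lambda|U'|$ on the central interval of each strip of positive width. This interval consists of the levels at distance at least $2\eta_{j}$ from each of its two edges $E_{j}$.

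The loops based at these levels stay in the fully trimmed strip. By Lemma \ref{order} they meet no discs other than those of its own edges. So near such a loop the metric is $dy^{2}+G^{2}dt^{2}$, where $G=1$ or, up to reflection, $G=1+\rho^{3/2}\zeta(y)\beta(t)/L$. The variation formulas and (\ref{fermi}) give
\[
U'=L\int GG_{y}\dot{t}^{2}\,ds,\qquad U''=L\int\left(Y'^{2}+\frac{G_{yy}}{G}Y^{2}\right)ds,
\]
where $Y$ is the normal variation field. The functions $G$, $\dot{t}$ and $Y$ are close to $1$, and $G_{yy}\geq 2|G_{y}|$. Hence $U''\geq|U'|\geq\Lambda|U'|$.

\medskip
\noindent\textbf{End of proof of Theorem \ref{main}:} Multiply the metric by $e^{2\varepsilon\varphi}$. It is close to $g$, so $\partial_{\varepsilon}U$ is $C^{2}$ close to $\Psi$. By the choice of $\Lambda$,
\[
U''-\Lambda|U'|\geq\varepsilon L^{2}/4
\]
on the central intervals, for small $\varepsilon>0$. Now $U''>\Lambda|U'|$ on the whole of $I$, while $U'$ is positive from the right endpoint of $I$ onwards and negative from the left endpoint backwards. So the metric is adapted to every strip.

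Taking all the parameters $\rho$ and $\varepsilon$ smaller than $1/n$, we obtain $g_{n}\rightarrow g$ in $C^{\infty}$ satisfying (C1), (C2) and (C3). For large $n$ these metrics are Anosov. \hfill$\square$

\end{document}
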